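# The telescope conjecture fails for finite groups and finite-dimensional algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field we construct a 15-dimensional algebra whose derived category has continuum many smashing subcategories containing no nonzero compact object. The same happens in the stable module categories of finite groups, including all large symmetric groups. This disproves the Krause–Solberg telescope conjecture for module categories. We also answer a question of Chen and Xi by constructing a finite-dimensional algebra with infinitely many inequivalent derived composition factors.

## 1. Introduction

Chen and Xi [CX] used universal localizations of tame hereditary algebras to construct recollements and stratifications of derived categories. Two basic questions underlie this subject. Does every recollement arise, as a universal localization does, by annihilating compact objects? Does a derived category with a finite stratification have only finitely many composition factors? We show that both answers are negative for finite-dimensional algebras.

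Throughout, $k$ is a field, $\otimes=\otimes_k$, algebras are finite-dimensional, and modules are right modules. We write $D(A)$ for the unbounded derived category and $\operatorname{per}A$ for its compact objects. For self-injective $A$, we write $\operatorname{StMod}A$ for the stable category of all modules.

A localizing subcategory $\mathcal S$ of a compactly generated triangulated category $\mathcal T$ is *smashing* if its inclusion has a coproduct-preserving right adjoint. Smashing subcategories correspond to recollements of $\mathcal T$. The *telescope conjecture* for $\mathcal T$ says that each of them is generated by compact objects of $\mathcal T$.

### Previous results

The conjecture holds for derived categories of commutative noetherian rings [Ne], hereditary rings [KŠ], and path algebras over commutative artinian rings [HS]. For a finite group $G$, Benson, Iyengar and Krause proved it for the tensor ideals of $\operatorname{StMod}kG$, and hence in full for $p$-groups [BIK, Theorem 11.12].

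It fails for certain non-noetherian commutative rings [Ke1] and for spectra [BHLS]. Frolov [Fr] recently gave a counterexample over a skew Laurent ring. He also announced, for a sequel, a counterexample in a smooth proper stable category, as proposed by Efimov.

For artin algebras, Krause and Solberg formulated the *telescope conjecture for module categories* [KS, Conjecture 7.9]. In the form studied in [AŠT, ŠŠ], it reads:

> If $(\mathcal X,\mathcal Y)$ is a hereditary cotorsion pair and both classes are closed under direct limits, then every module in $\mathcal X$ is a direct limit of finitely generated modules in $\mathcal X$.

This is known under bounds on homological dimensions [AŠT] and when the transfinite radical vanishes [Št]. Such pairs are always of countable type [ŠŠ]. To my knowledge, this conjecture has remained open, as has the telescope conjecture for stable categories of self-injective algebras and of finite groups.

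The derived Jordan–Hölder property fails for rings [CX], for finite-dimensional algebras [AKLY], and for quasi-hereditary algebras [Ka]. Question (4) of [CX] asks whether a derived category with a finite stratification has, at least, only finitely many composition factors.

### New results

Say that the telescope conjecture **fails strongly** in $\mathcal T$ if there are smashing subcategories $\mathcal S_I$, indexed by the subsets $I\subseteq\mathbb N$, such that

- $\mathcal S_I\subseteq\mathcal S_J$ if and only if $I\subseteq J$, and
- no $\mathcal S_I$ contains a nonzero compact object.

Say that an algebra *has $n$ parallel arrows* if it has non-isomorphic simple modules $S,S'$, both with endomorphism ring $k$, such that $\dim\operatorname{Ext}^1(S,S')\ge n$. For $n=1$ we say it *has an arrow*. Over an algebraically closed field, this just means that some block has at least two simple modules. Let $K_n$ be the path algebra of the quiver with two vertices and $n$ parallel arrows.

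**Theorem A.** *Let $k$ be any field. Suppose that either*

- *$B=B_1\otimes B_2$, where $B_1$ has three parallel arrows and $B_2$ has an arrow, or*
- *$B=B_1\otimes\dots\otimes B_5$, where each $B_i$ has an arrow.*

*Then the telescope conjecture fails strongly in $D(B)$. If $B$ is self-injective, it also fails strongly in $\operatorname{StMod}(B\otimes E)$ for every non-semisimple self-injective algebra $E$.*

For example, this applies to $K_3\otimes K_1$, which has dimension 15 and global dimension 2. By Beilinson's equivalences, it also applies to $D(\operatorname{Qcoh}(\mathbb P^2\times\mathbb P^1))$.

**Theorem B.** *Let $k$ be algebraically closed of characteristic $p>0$.*

1. *For a finite group $G$, the telescope conjecture holds in $\operatorname{StMod}k[G^6]$ if and only if $G$ is $p$-nilpotent. Otherwise it fails strongly, both there and in $D(k[G^5])$.*
2. *It fails strongly in $\operatorname{StMod}k\mathfrak S_n$ for every symmetric group $\mathfrak S_n$ with $n\ge 15p$.*

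So the tensor ideal hypothesis in [BIK] cannot be removed. The numerical bounds are not claimed to be optimal.

**Corollary C.** *The Krause–Solberg conjecture is false, even for group algebras. Each self-injective algebra above whose stable category exhibits strong failure has a hereditary cotorsion pair $(\mathcal X,\mathcal Y)$ such that both classes are closed under direct limits, $\mathcal X$ contains a nonprojective module, and every finitely generated module in $\mathcal X$ is projective.*

**Theorem D.** *Over every field there is a 71-dimensional algebra $A$ of finite global dimension such that every stratification of $D(A)$ has length at most six, but infinitely many pairwise derived inequivalent algebras occur as composition factors.*

We produce smashing subcategories from densely ordered chains of morphisms. That device is known: it underlies [Ke1], Krause's idempotent ideals [Kr2], and the theory of dualizable categories [Ef]. The new ingredients are a nilpotence criterion that excludes all compact objects (§2) and an explicit chain satisfying it (§3). The chain is modelled on the familiar ordering of string modules.

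## 2. A criterion for strong failure

In §§2–4, all categories and exact functors are $k$-linear. We identify $D^b(k)$ with the category of finite-dimensional graded vector spaces.

Let $W$ be the set of finite words in $0,1$ that begin with $0$. For $w,s\in W$, write $w\preceq s$ if $w$ is a prefix of $s$, possibly equal to $s$. Order $W$ linearly by the value of the binary fraction $0.w1$. Thus
$$w0\cdots\;<\;w\;<\;w1\cdots,$$
and each set $\{s: w\preceq s\}$ is an interval.

Let $X$ be a functor from $(W,\le)$ to a triangulated category. Let $\mathcal C$ be the full triangulated subcategory generated by all the $X_s$. Let $\mathcal C_n$ be the one generated by the $X_s$ with $s$ of length at most $n$.

**Definition 2.1.** The functor $X$ is a *tree chain* if there are exact functors $H$ and $L_w$ ($w\in W$) from $\mathcal C$ to $D^b(k)$ with the following properties.

- **(T1)** $H(X_s\to X_t)=0$ whenever $s<t$.
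- **(T2)** For each $n$, the ideal of morphisms of $\mathcal C_n$ killed by $H$ is nilpotent.
- **(T3)** $L_w\circ X$ is the constant functor $k$ on $\{s:w\preceq s\}$ and vanishes on all other words.

**Proposition 2.2.** *Let $X$ be a tree chain, let $\mathcal T$ be compactly generated, and let $F:\mathcal C\to\mathcal T$ be an exact functor with compact values. Suppose there is a natural isomorphism*
$$\operatorname{Hom}(FC,FC')\cong\bigoplus_{\lambda}\operatorname{Hom}(C,\Phi_\lambda C'),\tag{2.1}$$
*where $(\Phi_\lambda)$ is a nonempty family of exact endofunctors of $\mathcal C$ with $\Phi_\lambda\circ X\cong X[d_\lambda]$ for some integers $d_\lambda$. Then the telescope conjecture fails strongly in $\mathcal T$.*

In particular, this applies when $F$ is fully faithful.

*Proof.* **Step 1: the subcategories.** For $t\in W$, the words $t01^j$ increase with $j$, lie below $t$, and eventually exceed any given $s<t$. Put
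$$Y_t=\operatorname{hocolim}_j FX_{t01^j}.$$
Let $w_m=01^m0$ for $m\in\mathbb N$. None of these words is a prefix of another. For $I\subseteq\mathbb N$, let $W_I$ be the set of words having a prefix $w_m$ with $m\in I$. Let $\mathcal S_I$ be the localizing subcategory generated by the $Y_t$ with $t\in W_I$.

We claim that $M\in\mathcal S_I^\perp$ if and only if
$$\operatorname{Hom}^*(FX_t,M)\to\operatorname{Hom}^*(FX_s,M)\quad\text{is zero for all }s<t\text{ in }W_I.\tag{2.2}$$
The condition is necessary because $FX_s\to FX_t$ factors through $Y_t$. It is sufficient by the Milnor sequence, since a tower with zero transition maps has $\lim=\lim^1=0$.

The $FX_s$ are compact, so (2.2) is preserved by coproducts. Since $\mathcal S_I$ is generated by a set, its inclusion has a right adjoint. Hence $\mathcal S_I$ is smashing [Kr3, §§5.5, 7.2].

**Step 2: extending the test functors.** Let $\mathcal D$ be $\mathcal C$ or some $\mathcal C_n$. Each $\Phi_\lambda$ preserves $\mathcal D$. For an exact functor $L:\mathcal C\to D^b(k)$ and $M\in\mathcal T$, define a graded vector space
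$$L^{\mathcal D}(M)=\operatorname{Hom}(F-,M)\otimes_{\mathcal D}L=\operatorname*{colim}_{D\in\mathcal D,\;FD\to M}L(D).$$
Homological and cohomological functors on an essentially small triangulated category are filtered colimits of representable functors [Kr1, §2]. Consequently the displayed colimit is filtered, and $L^{\mathcal D}$ is homological. It preserves coproducts because $F$ has compact values. By (2.1) and Yoneda's lemma,
$$L^{\mathcal D}(FC)\cong\bigoplus_\lambda L(\Phi_\lambda C)\quad\text{naturally in }C\in\mathcal D.\tag{2.3}$$
In particular,
$$L^{\mathcal C}(Y_t[i])\cong\bigoplus_\lambda\operatorname{colim}_jL(X_{t01^j})[d_\lambda+i].$$

By (T3), $L_{w_m}^{\mathcal C}$ therefore vanishes on $\mathcal S_I$ exactly when $m\notin I$. So $\mathcal S_I\subseteq\mathcal S_J$ if and only if $I\subseteq J$. By (T1), $H^{\mathcal C}$ vanishes on every $\mathcal S_I$.

**Step 3: compact objects.** Let $M\in\mathcal S_I$ be compact. It lies in the localizing subcategory generated by the compact objects $FX_s$. It therefore lies in $\operatorname{thick}(F\mathcal D)$ for some $\mathcal D=\mathcal C_n$.

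By (2.3), the natural map $H^{\mathcal D}\to H^{\mathcal C}$ is invertible on $F\mathcal D$, and hence on $\operatorname{thick}(F\mathcal D)$. Thus $H^{\mathcal D}(M)=0$.

Take any $f_0:FD_0\to M$ with $D_0\in\mathcal D$. The finite-dimensional space $H(D_0)$ dies in the filtered colimit $H^{\mathcal D}(M)$. So we can write $f_0=f_1\circ Fg_1$, where $g_1:D_0\to D_1$ is a morphism of $\mathcal D$ with $H(g_1)=0$. Repeating the argument gives, for every $N$,
$$f_0=f_N\circ F(g_N\cdots g_1),\qquad H(g_i)=0.$$
By (T2), $f_0=0$. Hence $M$ is right orthogonal to $\operatorname{thick}(F\mathcal D)$, which contains $M$. So $M=0$. ∎

## 3. Construction of a tree chain

**Proposition 3.1.** *Let $Q$ be a finite connected acyclic quiver with one more arrow than vertices, and let $A=kQ\otimes K_1$. Then $\operatorname{per}A$ contains a tree chain.*

For an abelian category $\mathcal A$, write $\operatorname{Mor}\mathcal A$ for its category of morphisms. Then $\operatorname{mod}A=\operatorname{Mor}(\operatorname{mod}kQ)$, and $A$ has global dimension 2. We first build the chain over an infinite tree, and then transport it to $A$.

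### 3.1. Diagrams on a tree

Let $\Gamma$ be the quiver with vertices $a_w,c_w$ ($w\in W$) and the following arrows:
$$\begin{aligned}
&a_w\to c_w,\quad c_w\to a_{w0},\quad c_w\to a_{w1}&&\text{if $w$ ends in }0,\\
&a_w\leftarrow c_w,\quad c_w\leftarrow a_{w0},\quad c_w\leftarrow a_{w1}&&\text{if $w$ ends in }1.
\end{aligned}$$
Its underlying graph is a subdivided binary tree. Let $\operatorname{rep}\Gamma$ be the category of representations of finite total dimension. We view an object of $\operatorname{Mor}(\operatorname{rep}\Gamma)$ as a $\Gamma$-shaped diagram of linear maps.

For a linear map $U=(U'\to U'')$, put $\varphi_0U=U''$ and $\varphi_1U=U'$, and let $\kappa U$ be its cone. Set
$$U_0=(0\to k),\qquad P=(k\xrightarrow{1}k),\qquad U_1=(k\to0).$$
There is an exact sequence
$$0\to U_0\to P\to U_1\to0.\tag{3.1}$$
Note that $\varphi_iU_i=k$, that $\varphi_{1-i}U_i=0$, and that $\kappa P$ is acyclic.

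For $s\in W$, define a diagram $Z_s$ as follows. If $w\preceq s$ ends in $i$, and $j=1-i$, put
$$Z_s(a_w)=U_i,\qquad Z_s(c_w)=\begin{cases}P&\text{if }wj\preceq s,\\U_i&\text{otherwise.}\end{cases}$$
All other values are zero. An arrow between two nonzero values acts by the identity or by one of the two maps in (3.1). The orientation of $\Gamma$ was chosen to make this possible.

Each space $\varphi_iZ_s(v)$ is $0$ or $k$. For $s<t$, define $Z_s\to Z_t$ to be the identity wherever both spaces are $k$.

To see that this is a morphism, let $w$ be the longest common prefix of $s$ and $t$. The two diagrams agree along the path from the root to $a_w$, and their supports are disjoint beyond $c_w$. So it suffices to look at the values at $(a_w;c_w;a_{w0},a_{w1})$:

| | word $w0\cdots$ | word $w$ | word $w1\cdots$ |
|---|---|---|---|
| $w$ ends in $0$ | $(U_0;U_0;U_0,0)$ | $(U_0;U_0;0,0)$ | $(U_0;P;0,U_1)$ |
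| $w$ ends in $1$ | $(U_1;P;U_0,0)$ | $(U_1;U_1;0,0)$ | $(U_1;U_1;0,U_1)$ |

In each row, the maps from left to right commute with the three arrows at $c_w$, because the composite in (3.1) is zero.

For fixed $i$ and $v$, the set of $s$ with $\varphi_iZ_s(v)=k$ is an interval. Hence these morphisms compose correctly, and $Z$ is a functor on $W$.

### 3.2. Transport to $A$

Choose a spanning tree of $Q$. Exactly two arrows lie outside it. Consider the finite-dimensional representations of $Q$ in which all arrows of the spanning tree are invertible. They form a subcategory closed under kernels, cokernels and extensions. It is equivalent to the category $\mathcal V$ of finite-dimensional vector spaces with two operators $x,y$.

We construct exact functors
$$\iota:\operatorname{rep}\Gamma\to\mathcal V,\qquad\rho:\mathcal V\to\operatorname{rep}\Gamma,\qquad\rho\iota\cong\mathrm{id}.$$
Choose distinct monic irreducible polynomials $p_v\in k[x]$, one for each vertex $v$ of $\Gamma$. Put $k_v=k[x]/(p_v)$, and choose a linear form $\theta_v$ on $k_v$ with $\theta_v(1)=1$. (If $k$ is infinite, one can take every $p_v$ linear.)

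Define $\iota M=\bigoplus_vM_v\otimes k_v$. The operator $x$ acts on the factors $k_v$. For $m\in M_v$ and $f\in k_v$, set
$$y(m\otimes f)=\theta_v(f)\Big(m\otimes1+\sum_{\alpha:v\to v'}\alpha(m)\otimes1\Big).$$

Conversely, for $V\in\mathcal V$, let $\pi_v$ be the projection onto the $p_v$-primary component for $x$. In the Fitting decomposition of $\pi_vV$ under $\pi_vy$, let $V_v$ be the summand on which $\pi_vy$ is invertible. The resulting projection $\varepsilon_v:V\to V_v$ is natural in $V$. Let $\rho V$ have the spaces $V_v$, with an arrow $v\to v'$ acting by $\varepsilon_{v'}y$. This functor is exact, since each $V_v$ is a natural direct summand of $V$.

For $V=\iota M$, the operator $\pi_vy$ on $\pi_vV$ is a projection onto $M_v\otimes1$. It follows that $\rho\iota\cong\mathrm{id}$.

The images under $\iota$ of the simple representations of $\Gamma$ are simple. Let $\mathcal W\subseteq\mathcal V$ be the Serre subcategory they generate. It contains the image of $\iota$. The exact functor $\rho$ kills no simple object of $\mathcal W$, so it is faithful on $\mathcal W$.

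**Lemma 3.2.** *The functor $D^b(\operatorname{Mor}\mathcal W)\to D^b(\operatorname{mod}A)=\operatorname{per}A$ is fully faithful.*

*Proof.* The groups $\operatorname{Hom}$ and $\operatorname{Ext}^1$ in $\mathcal W$ agree with those in $\operatorname{mod}kQ$. Thus $\operatorname{Ext}^1_{\mathcal W}(V,-)$ is right exact, and higher Ext groups vanish in both categories. Hence $D^b(\mathcal W)\to D^b(\operatorname{mod}kQ)$ is fully faithful.

For any abelian category $\mathcal A$, the objects $(0\to V)$ and $(V\xrightarrow{1}V)$ generate $D^b(\operatorname{Mor}\mathcal A)$. By adjunction, their graded Hom spaces to an object $(V'\to V'')$ are $\operatorname{Ext}^*_{\mathcal A}(V,V'')$ and $\operatorname{Ext}^*_{\mathcal A}(V,V')$, respectively. The lemma follows by dévissage. ∎

Put $X_s=\iota Z_s$. By the lemma, $\rho$ induces an exact functor on the subcategory $\mathcal C\subseteq\operatorname{per}A$ generated by the $X_s$. For $C\in\mathcal C$, write $C(v)$ for the value of $\rho C$ at $v$. Then $X_s(v)=Z_s(v)$.

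### 3.3. The test functors

For adjacent vertices $v,v'$ and $\psi\in\{\varphi_0,\varphi_1,\kappa\}$, let $\psi C(v,v')$ be the cone of the map between $\psi C(v)$ and $\psi C(v')$ given by the arrow joining them.

For $w$ ending in $i$, and $j=1-i$, consider the four exact functors $\mathcal C\to D^b(k)$ sending $C$ to
$$\varphi_jC(a_w),\qquad\varphi_iC(a_w,c_w),\qquad\varphi_jC(c_w,a_{wj}),\qquad\kappa C(c_w,a_{wi}).\tag{3.2}$$
Let $H$ be the direct sum of these functors over all $w$. On each object only finitely many summands are nonzero. Put $L_wC=\varphi_iC(a_w)$. Then (T3) is immediate.

**Verification of (T1).** If $w\not\preceq s$, all four complexes (3.2) are zero for $C=X_s$. Otherwise the values of $X_s$ at $(a_w;c_w;a_{wi},a_{wj})$ are
$$(U_i;U_i;U_i,0),\qquad(U_i;P;0,U_j),\qquad\text{or}\qquad(U_i;U_i;0,0),$$
according as $wi\preceq s$, $wj\preceq s$, or $w=s$. In the first two cases all four complexes are acyclic. So each summand of $H$ is nonzero on at most one $X_s$. This gives (T1).

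**Verification of (T2).** Let $\mathfrak a$ be the ideal of $\mathcal C_n$ killed by $H$. Call an exact functor $\mathcal C_n\to D^b(k)$ *controlled* if it kills some power of $\mathfrak a$. The functors (3.2) are controlled. If two terms of a functorial triangle are controlled, the long exact sequence shows that the third is too, with the two exponents adding.

Call a vertex $v$ controlled if both $C\mapsto\varphi_0C(v)$ and $C\mapsto\varphi_1C(v)$ are. It is equivalent to require this for any two of $\varphi_0,\varphi_1,\kappa$.

If $w$ has length greater than $n$, these functors at $a_w$ and $c_w$ vanish on $\mathcal C_n$. Now suppose that $a_{w0}$ and $a_{w1}$ are controlled. The last two functors in (3.2) show that $c_w$ is controlled. The first two then show that $a_w$ is controlled. By descending induction on length, every vertex is controlled.

Only finitely many vertices contribute, so a single power $\mathfrak a^N$ is killed by all the functors $C\mapsto\varphi_iC(v)$. Since $\rho$ is exact and faithful on $\mathcal W$, every morphism in $\mathfrak a^N$ induces zero on cohomology.

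Over a ring of global dimension $d$, a composite of $d+1$ morphisms that induce zero on cohomology is zero in the derived category [Ch, §8]. Hence $\mathfrak a^{3N}=0$. This proves Proposition 3.1. ∎

## 4. Algebras and finite groups

### Proof of Theorem A

Call $A$ a *nil-retract* of $B$ if there are an idempotent $e\in B$ and algebra maps $A\to eBe\to A$ such that the composite is the identity and the second map has nilpotent kernel. This relation is preserved by tensor products, and by replacing $A$ with a corner $fAf$, where $f$ is an idempotent.

Suppose that $B$ has $n$ parallel arrows. We show that $K_n$ is a nil-retract of $B$. Let $J=\operatorname{rad}B$, choose orthogonal primitive idempotents $e_1,e_2$ for the two simple modules, and put $e=e_1+e_2$. Choose $u_1,\dots,u_n\in e_1Je_2$ linearly independent modulo $J^2$. Choose a complement $N\supseteq e_1J^2e_2$ to their span in $e_1Je_2$. Then
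$$eBe=\langle e_1,e_2,u_1,\dots,u_n\rangle\oplus(e_1Je_1+e_2Je_2+e_2Je_1+N).$$
The first summand is a subalgebra isomorphic to $K_n$, and the second is a nilpotent ideal.

The algebra $K_1^{\otimes4}$ is the incidence algebra of the poset of subsets of $\{1,2,3,4\}$. Its corner at the subsets
$$1,\ 2,\ 3,\ 4,\ 12,\ 13,\ 14,\ 23,\ 24$$
is the path algebra of a connected acyclic quiver with nine vertices and ten arrows. The quiver of $K_3$ has two vertices and three arrows. So in both cases of Theorem A, some algebra $A$ as in Proposition 3.1 is a nil-retract of $B$.

Let $X$ be a tree chain in $\operatorname{per}A$. We claim that
$$X'=X\otimes^{\mathbf L}_AeB\tag{4.1}$$
is a tree chain in $\operatorname{per}B$.

Identify $\operatorname{thick}(eB)$ with $\operatorname{per}(eBe)$, and let $\Psi=-\otimes^{\mathbf L}_{eBe}A$. Then $\Psi X'\cong X$. Let $\mathfrak n$ be the kernel of $eBe\to A$. Suppose $\Psi$ kills a map $f:C\to C'$ between bounded complexes of finitely generated projectives. Lifting a null-homotopy shows that $f$ is homotopic to a map with image in $C'\mathfrak n$. Hence the ideal of morphisms killed by $\Psi$ is nilpotent. So $H\Psi$ and the $L_w\Psi$ satisfy (T1)–(T3), which proves the claim.

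Proposition 2.2, with $F$ the inclusion, now gives strong failure in $D(B)$.

Next let $B$ and $E$ be self-injective. Then so is $B\otimes E$, and the compact objects of its stable category form the category $D^b(\operatorname{mod}B\otimes E)/\operatorname{per}(B\otimes E)$ [Ri]. For $C,C'\in\operatorname{per}B$ and $V,V'\in\operatorname{mod}E$, the tensor product gives a natural map
$$\bigoplus_{d\in\mathbb Z}\operatorname{Hom}(C,C'[d])\otimes\underline{\operatorname{Hom}}_E(V,V'[-d])\longrightarrow\underline{\operatorname{Hom}}_{B\otimes E}(C\otimes V,C'\otimes V').\tag{4.2}$$
When $C$ and $C'$ are shifts of $B$, this is bijective by the induction–restriction adjunction for $E\subseteq B\otimes E$. By dévissage it is always bijective.

If $E$ is not semisimple, choose a nonprojective $V$ and put $F=-\otimes V$. Choosing a homogeneous basis of the nonzero space $\bigoplus_d\underline{\operatorname{Hom}}_E(V,V[-d])$ turns (4.2) into (2.1), with each $\Phi_\lambda$ a shift. Proposition 2.2 completes the proof. ∎

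### Proof of Theorem B(1)

The principal block of $kG$ has a single simple module if and only if $G$ is $p$-nilpotent [Na, Chapter 6]. So if $G$ is not $p$-nilpotent, then $kG$ has an arrow and is not semisimple. Apply Theorem A with $B=k[G^5]$ and $E=kG$.

If $G$ is $p$-nilpotent, so is $G^6$. Every block of $k[G^6]$ is then nilpotent, and hence Morita equivalent to the group algebra of a $p$-group [Pu]. For a $p$-group, every localizing subcategory of the stable category is a tensor ideal. So the telescope conjecture holds for each block by [BIK, Theorem 11.12], and therefore for their product. ∎

### Proof of Theorem B(2)

Put $m=2$ if $p$ is odd, and $m=3$ if $p=2$. In the symmetric group on $\mathbb F_p\times\{1,\dots,m\}$, let $z$ be translation by $1$ in the first coordinate. Since $p\nmid m$, its centralizer is
$$C_p\wr\mathfrak S_m=\langle z\rangle\times D.$$
Here $D$ is dihedral of order $2p$ for odd $p$, and $D\cong\mathfrak S_4$ for $p=2$. In both cases $kD$ has an arrow.

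Let $G=\mathfrak S_n$ with $n\ge5mp$. Take five disjoint copies of this construction, and put
$$E=\langle z_1,\dots,z_5\rangle,\qquad L=D^5\times E.$$
Let $N$ be the group of elements of $G$ that normalize $E\cong\mathbb F_p^5$ and act on it by a scalar. Since $C_G(E)=L\times\mathfrak S_{n-5mp}$, we have
$$N=(L\rtimes\mathbb F_p^\times)\times\mathfrak S_{n-5mp},$$
where $\mathbb F_p^\times$ multiplies all the first coordinates simultaneously.

**An invariant chain.** We choose the chain (4.1) in $\operatorname{per}k[D^5]$ so that it is invariant up to isomorphism under $\mathbb F_p^\times$. For $p=2$ there is nothing to prove.

For odd $p$, write $D=\langle g\rangle\rtimes\langle\tau\rangle$. An element $a\in\mathbb F_p^\times$ fixes $\tau$ and sends $g$ to $g^a$. Put
$$e_\pm=\tfrac12(1\pm\tau),\qquad u=\sum_{b\in\mathbb F_p^\times}b^{-1}g^b.$$
Then $u\equiv1-g$ modulo $(g-1)^2$, and $\tau u\tau=-u$, and $a$ sends $u$ to $au$. Use the subalgebra $\langle e_+,e_-,e_+ue_-\rangle$ as the copy of $K_1$ in $kD$. The element $a$ acts on it as conjugation by $ae_++e_-$. Hence $a$ acts on the corner $A$ of $K_1^{\otimes5}$ by an inner automorphism. The chain (4.1) is therefore invariant.

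**Induction to $G$.** We use standard properties of rank varieties [Be, Chapter 5]. Choose a line $\ell\subset E\otimes_{\mathbb F_p}k$ that lies in no proper $\mathbb F_p$-rational subspace and is preserved by no nonscalar element of $GL_5(\mathbb F_p)$. This only excludes a finite union of proper subspaces.

Let $V$ be a finite-dimensional $kE$-module with rank variety $\ell$. It is not projective, but its restriction to every proper subgroup is. We claim that
$$\widehat{\operatorname{Ext}}{}^*_{E\cap{}^yE}(V,{}^yV)=0\qquad\text{for }y\in G\setminus N.\tag{4.3}$$
If $y$ does not normalize $E$, the restriction of $V$ to $E\cap{}^yE$ is projective. If it does, then $V$ and ${}^yV$ have distinct lines as rank varieties. In both cases the Tate Ext groups vanish.

For $C\in\operatorname{per}k[D^5]$, put $FC=\operatorname{Ind}_L^G(C\otimes V)$. Mackey's formula gives
$$\underline{\operatorname{Hom}}_G(FC,FC')\cong\bigoplus_{LxL}\underline{\operatorname{Hom}}_{L\cap{}^xL}\big(C\otimes V,{}^x(C'\otimes V)\big).$$

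Suppose $x\notin N$. When $C$ and $C'$ are shifts of $k[D^5]$, the objects $C\otimes V$ and $C'\otimes V$ are shifts of $\operatorname{Ind}_E^LV$. The term for $x$ is then a sum of groups (4.3) with $y\in LxL$, so it vanishes. By dévissage it vanishes for all $C,C'$.

The remaining double cosets are represented by the elements $x\in\mathbb F_p^\times\times\mathfrak S_{n-5mp}$, which normalize both $D^5$ and $E$. Applying (4.2) to these terms yields (2.1), with each $\Phi_\lambda$ a conjugation by such an $x$ followed by a shift. The family is nonempty because of the term $x=1$. Our chain is invariant under these conjugations, so Proposition 2.2 applies. ∎

### Proof of Corollary C

Let $\mathcal S\neq0$ be a smashing subcategory of the stable category with no nonzero compact object. Let $\mathcal X$ and $\mathcal Y$ be the classes of modules lying in $\mathcal S$ and $\mathcal S^\perp$, respectively. We have $\mathcal S={}^\perp(\mathcal S^\perp)$, and $\operatorname{Ext}^i(M,M')=\underline{\operatorname{Hom}}(M,M'[i])$ for $i>0$. Hence $(\mathcal X,\mathcal Y)$ is a hereditary cotorsion pair.

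The projections onto $\mathcal S$ and $\mathcal S^\perp$ preserve coproducts. Composing them with the functors $\underline{\operatorname{Hom}}(C,-)$, for compact $C$, shows that each of $\mathcal X$ and $\mathcal Y$ is the common kernel of a family of coproduct-preserving homological functors.

For any such functor $h$, the natural map
$$\underline{\operatorname{Hom}}(-,M)\otimes_{\operatorname{stmod}}h\to h(M)$$
is invertible for compact $M$, and hence for all $M$. Its source commutes with direct limits of modules. So $\mathcal X$ and $\mathcal Y$ are closed under direct limits.

Finally, the finitely generated modules in $\mathcal X$ are projective, and so are their direct limits. But $\mathcal X$ contains a nonprojective module, because $\mathcal S\ne0$. ∎

## 5. Infinitely many derived composition factors

We use the terminology of [CX, §4.3]. A ring is *derived simple* if its derived category is not a nontrivial recollement of derived categories of rings. A *stratification* is obtained by iterating such recollements until derived simple rings are reached. These rings are its *composition factors*.

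We need the following result [AKLY, Theorem I]. Suppose that $A$ is finite-dimensional and that $D(A)$ is a recollement of $D(A')$ and $D(A'')$. Then $A'$ and $A''$ are finite-dimensional, and their numbers of simple modules add up to that of $A$. If $A$ has finite global dimension, so do $A'$ and $A''$.

**Lemma 5.1.** *Let $R$ have finite global dimension, and let $\Theta$ be a finite-dimensional bimodule with $\Theta\otimes_R^{\mathbf L}\Theta=0$. Then the trivial extension $A=R\ltimes\Theta$ has finite global dimension.*

*Proof.* View $U\in\operatorname{per}R$ as a complex over $A$ through the projection $A\to R$. There is a triangle
$$U\otimes_R^{\mathbf L}\Theta\to U\otimes_R^{\mathbf L}A\to U\to.$$
The same triangle with $U\otimes^{\mathbf L}_R\Theta$ in place of $U$ has first term zero, so $U\otimes^{\mathbf L}_R\Theta$ is perfect over $A$. Hence so is $U$. This applies to every simple $A$-module. ∎

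### 5.1. The factors

Let $B_0$ be given by arrows $a:1\to2$ and $b:2\to1$ with the relation $ba=0$, composing paths from left to right. It has basis $e_1,e_2,a,b,ab$ and global dimension 2. Let $S_2$ be the simple right module at vertex 2, and put
$$M=B_0e_1\otimes S_2,\qquad B_m=B_0\ltimes M^{\oplus m}.$$
These are two-vertex algebras of the kind studied in [LY]. Since $S_2e_1=0$, we have $M\otimes^{\mathbf L}_{B_0}M=0$. So $B_m$ has finite global dimension.

**Lemma 5.2.** *The algebras $B_m$ with $m$ odd are derived simple and pairwise derived inequivalent.*

*Proof.* The Euler form $\chi$ on $K_0(\operatorname{per}B_m)$ is given by the Cartan matrix
$$\begin{pmatrix}2&2m+1\\1&m+1\end{pmatrix}.$$
It has determinant 1, and for odd $m$ every value $\chi(U,U)$ is even.

Suppose there is a nontrivial recollement. Each outer algebra has one simple module and finite global dimension, so it is Morita equivalent to a division algebra. The fully faithful functor $j_!$ preserves compact objects. So there is $U\in\operatorname{per}B_m$ whose graded endomorphism algebra is a division algebra $\Delta$ in degree zero.

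Put $d=\dim_k\Delta=\chi(U,U)$. Every value of $\chi(U,-)$ is divisible by $d$. By unimodularity, the class $[U]$ is divisible by $d$. Thus $d^2\mid d$, so $d=1$. This contradicts the evenness of $\chi(U,U)$.

The difference between the Cartan matrix and its transpose has determinant $4m^2$. This is a derived invariant, so it distinguishes the $B_m$. (The centre of $B_m$ is $k$, so we need not assume that equivalences are $k$-linear.) ∎

### 5.2. One algebra with every $B_m$ as a factor

Grade $\Sigma=k[x,y]$ by $\deg x=1$ and $\deg y=2$. We use the following standard facts about the associated weighted projective line [GL].

- For $j-i\ge-2$, the space $\operatorname{Hom}^*(\mathcal O(i),\mathcal O(j))$ equals $\Sigma_{j-i}$, concentrated in degree zero.
- Any three consecutive line bundles $\mathcal O(i)$ generate the bounded derived category.

In particular, $\mathcal O\oplus\mathcal O(1)\oplus\mathcal O(2)$ is a tilting bundle. Its endomorphism algebra $\Lambda$ is the 7-dimensional tame hereditary algebra of type $\widetilde A_{2,1}$. We identify the two bounded derived categories.

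Let $N=\operatorname{coker}(y:\mathcal O(-2)\to\mathcal O)$. Multiplication by $x$ gives $N\cong N(1)$. So for every $n$ there is an exact sequence
$$0\to\mathcal O(n-2)\to\mathcal O(n)\to N\to0,\tag{5.1}$$
and $\operatorname{Hom}^*(\mathcal O(n),N)=k$ in degree zero. Thus $N$ is a 3-dimensional $\Lambda$-module. Let $\epsilon\in\Lambda$ be the idempotent corresponding to $\mathcal O$. Then $\dim\Lambda\epsilon=4$.

Define
$$R=B_0\otimes\Lambda,\qquad A=R\ltimes\big(M\otimes(\Lambda\epsilon\otimes N)\big).$$
This algebra has dimension $35+36=71$ and six simple modules. It has finite global dimension by Lemma 5.1. By [AKLY, Theorem I], all its stratifications have length at most six.

Write $\operatorname{ind}=-\otimes^{\mathbf L}_RA$, and let $\operatorname{res}$ be its right adjoint, restriction to $R$. For $U\in\operatorname{per}B_0$ and $T\in\operatorname{per}\Lambda$,
$$\operatorname{res}\operatorname{ind}(U\otimes T)\cong(U\otimes T)\oplus\big((U\otimes^{\mathbf L}_{B_0}M)\otimes\operatorname{Hom}^*(\mathcal O,T)\otimes N\big).\tag{5.2}$$

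### Proof of Theorem D

Fix $m\ge1$ and put $n=2m-1$, so that $\dim\Sigma_n=m$. Let
$$Z=\operatorname{ind}(B_0\otimes\mathcal O(n)).$$
By adjunction and (5.2), $\operatorname{Hom}^*(Z,Z)$ is concentrated in degree zero, and
$$\operatorname{End}(Z)\cong B_0\ltimes(M\otimes\Sigma_n)\cong B_m.$$

We now construct a tilting object for $Z^\perp$. Put
$$S=\operatorname{coker}\big(x:\mathcal O(n-2)\to\mathcal O(n-1)\big),\qquad T=\mathcal O(n-1)\oplus S.$$
The defining sequence of $S$ gives
$$\operatorname{Hom}^*(S,\mathcal O(n-1))=0,$$
$$\operatorname{Hom}^*(\mathcal O(n-1),S)\cong\operatorname{Hom}^*(S,S)\cong\operatorname{Hom}^*(S,\mathcal O(n-2)[1])\cong k,$$
with $k$ in degree zero. Also $\operatorname{Hom}^*(\mathcal O(n-1),\mathcal O(n-2))=0$, and multiplication by $x$ is injective on $\Sigma$. Consequently, the three spaces
$$\operatorname{Hom}^*(T,T),\qquad\operatorname{Hom}^*(T,\mathcal O(n-2)[1]),\qquad V:=\operatorname{Hom}^*(\mathcal O,T)\tag{5.3}$$
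are concentrated in degree zero.

By (5.2), $M\otimes V\otimes N$ is a summand of $\operatorname{res}\operatorname{ind}(B_0\otimes T)$. The map $\mathcal O(n)\to N$ therefore induces, by adjunction, the first map of a triangle
$$\operatorname{ind}(M\otimes V\otimes\mathcal O(n))\to\operatorname{ind}(B_0\otimes T)\to Y\to.\tag{5.4}$$
The first term lies in $\operatorname{thick}(Z)$, because $M$ is perfect over $B_0$. Its restriction to $R$ is just $M\otimes V\otimes\mathcal O(n)$, because $M\otimes^{\mathbf L}_{B_0}M=0$. So (5.1) gives
$$\operatorname{res}Y\cong(B_0\otimes T)\oplus\big(M\otimes V\otimes\mathcal O(n-2)[1]\big).$$

Both $T$ and $\mathcal O(n-2)$ are right orthogonal to $\mathcal O(n)$. Hence $\operatorname{Hom}^*(Z,Y)=0$. Applying $\operatorname{Hom}^*(-,Y)$ to (5.4) now gives
$$\operatorname{Hom}^*(Y,Y)\cong\operatorname{Hom}^*_R(B_0\otimes T,\operatorname{res}Y).$$
By (5.3), this is concentrated in degree zero.

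The objects $T$ and $\mathcal O(n)$ generate $\operatorname{per}\Lambda$, so $Z$ and $Y$ generate $\operatorname{per}A$. Thus $Y$ is a compact generator of $Z^\perp$. By derived Morita theory [Ke2], the localizing subcategory generated by $Z$ is equivalent to $D(B_m)$, and $Z^\perp\simeq D(\operatorname{End}Y)$. Since $Z$ is compact, $D(A)$ is a recollement of these two categories.

Complete this recollement to a stratification by stratifying $D(\operatorname{End}Y)$. By Lemma 5.2, every $B_m$ with $m$ odd is then a composition factor of $D(A)$, and these factors are pairwise derived inequivalent. ∎
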